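\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\area{\mathrm{area}}
\def\dist{\mathrm{dist}}
\def\n{\mathbf n}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Areas of minimal surfaces determine the hyperbolic metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a negatively curved metric on a closed hyperbolic $3$-manifold is isometric to the hyperbolic metric if the two metrics assign the same least area to every homotopy class of almost-Fuchsian surfaces. No comparison between their curvatures is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic metrics are characterized by the lengths of their closed geodesics. Hamenst\"adt \cite{ham}, using the theorem of Besson--Courtois--Gallot \cite{BCG}, showed that if a negatively curved metric on a closed hyperbolic manifold gives every free homotopy class of curves the same least length as the hyperbolic metric, then the two metrics are isometric. On surfaces this goes back to Otal \cite{otal} and Croke \cite{croke}.

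By the work of Kahn and Markovic \cite{KM,KM2}, a closed hyperbolic $3$-manifold also contains a rich family of essential surfaces. Calegari, Marques, and Neves \cite{CMN} began the study of their areas as a two-dimensional counterpart of the length spectrum. In this paper we prove the counterpart of Hamenst\"adt's theorem.

We follow the notation of \cite{CMN}. Let $M=\H^3/\Gamma$ be a closed orientable $3$-manifold with hyperbolic metric $\bar h$. For $\varepsilon>0$, let $S_\varepsilon(M)$ be the set of homotopy classes of closed orientable essential surfaces whose limit set is a $(1+\varepsilon)$-quasicircle. Given a metric $h$ and such a class $\Pi$, set
$$\area_h(\Pi)=\inf\{\area_h(\Sigma):\Sigma\in\Pi\}.$$
The function $\Pi\mapsto\area_h(\Pi)$ is the {\em marked area spectrum} of $h$.

\begin{thm}\label{main.thm}
Let $h$ be a smooth metric on $M$ with negative sectional curvature. If for some $\varepsilon>0$
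$$\area_h(\Pi)=\area_{\bar h}(\Pi)\quad\text{for all }\Pi\in S_\varepsilon(M),$$
then $h$ is isometric to $\bar h$ by a diffeomorphism homotopic to the identity.
\end{thm}

This conclusion was known under a curvature comparison. It follows from the entropy rigidity theorem of \cite{CMN} when $h$ has sectional curvature at most $-1$, and from that of Lowe--Neves \cite{LN} when $h$ has scalar curvature at least $-6$. As Alvarez, Lefeuvre, Lowe, and Smith point out in \cite{ALLS}, the known rigidity results for the marked area spectrum all depend on the hyperbolic metric being extremal for a curvature bound. Without such a bound there is no inequality whose equality case one could analyze. Moreover, least area surfaces for $h$ need not be unique or strictly stable.

Our proof has three steps. The first holds for every negatively curved metric. We bend a closed surface along two closed geodesics that are far apart, and compare the areas obtained by bending along neither, one, or both of them. The resulting second difference decays like the Green's function of the Jacobi operator. So the marked area spectrum determines the rates of decay of that Green's function (Theorem \ref{green.thm}). The second step is an inverse problem at infinity. We show that these rates force the Jacobi operators for $h$ to converge to $-\Delta+2$ on $\H^2$ (Theorem \ref{inverse.thm}). In the limit, every round circle at infinity bounds an $h$-minimal disc with this Jacobi operator. In the third step we use these discs to measure distances, and find that $h$ and $\bar h$ have proportional marked length spectra. The case of two metrics of variable curvature remains open.

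We close with related work and the sources of some ideas. Marques and Neves \cite{MN} proved sharp inequalities between the minimal surface entropy and the Liouville entropy. Alvarez, Lowe, and Smith \cite{ALS} obtained rigidity under curvature bounds for surfaces of constant extrinsic curvature. On compact manifolds with boundary, the recovery of a metric from areas is studied in \cite{ABN,ALLS,CLLT}, and the passage from areas to an inverse problem for the Jacobi operator is due to Alexakis--Balehowsky--Nachman \cite{ABN}. In our setting there is no boundary curve to vary smoothly, the metric is unknown all the way to infinity, and the potential does not decay.

The second difference of areas is modeled on the cross ratios of \cite{otal}. Surfaces were bent along closed geodesics in \cite{KM2}, and the wheels in Section \ref{bending.section} adapt those of Kahn--Wright \cite{KW}. Section \ref{inverse.section} uses the classical Moutard transformation, a barycenter map in the style of \cite{BCG}, nonvanishing solutions of a Beltrami equation as in Astala--P\"aiv\"arinta \cite{AP}, and a special case of the Kowalski--S\l odkowski theorem \cite{KS}.

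\section{Notation and preliminaries}

Surfaces in $M$ are immersed, and a tilde denotes a lift to $\H^3$. The letter $g$ stands for any smooth negatively curved metric on $M$. We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\asymp B$ if also $B\lesssim A$.

\subsection{Flat surfaces}
A surface is {\em $\eta$-flat} if its principal curvatures for $\bar h$ are at most $\eta$ in absolute value. If $S$ is closed and $\eta$-flat with $\eta\leq1/2$, then $\tilde S$ is a quasi-isometrically embedded plane, its normal exponential map is a diffeomorphism onto $\H^3$, and its limit set is a $(1+O(\eta))$-quasicircle \cite{epstein,uhlenbeck}. Conversely, for $\varepsilon$ small, each class in $S_\varepsilon(M)$ contains a unique $\bar h$-minimal surface, and this surface is $O(\varepsilon)$-flat \cite{seppi,uhlenbeck}.

We will also use Scott's theorem \cite{scott}: if $H<\pi_1(S)$ is finitely generated, then each compact subset of $\tilde S/H$ embeds in an intermediate finite cover of $S$.

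\subsection{Least area surfaces}\label{least.section}
Let $S$ be closed, oriented, and $1/2$-flat. Set $\pi=\pi_1(S)$ and $N=\H^3/\pi\simeq S\times\R$. The following facts are known.
\begin{itemize}
\item[(L1)] Least area surfaces for $g$ homotopic to $S$ exist \cite{SY}. Their second fundamental forms and all derivatives of these are bounded in terms of $g$ \cite{schoen}. Their lifts lie within a distance $K=K(g)$ of $\tilde S$ \cite[Section 3]{CMN}.
\item[(L2)] They are embedded in $N$, and any two of them are disjoint or equal. Their finite covers are least area, and their lifts to $\H^3$ are planes in which every disc is least area. If two planes cover closed least area surfaces in $M$ and their limit sets do not cross, then they are disjoint or equal \cite[Sections 2--4 and 6]{FHS}.
\end{itemize}
The statements in (L2) about $N$ and its covers do not need negative curvature. They hold for any metric on $N$ for which the ends are foliated by convex surfaces.

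By compactness there is a {\em highest} least area surface $\Sigma\subset N$. The {\em height} of a point is its signed distance to $\Sigma$. We give $\Sigma$ the hyperbolic metric conformal to the induced one. The induced curvature is pinched between two negative constants, so the conformal factor is bounded above and below in terms of $g$. The area of the normal graph of a function $u$ with small $C^1$ norm is
\begin{equation}\label{expansion}
\mathcal A(u)=\mathcal A(0)+\frac12\int|\nabla u|^2+Vu^2+O\big((|u|+|\nabla u|)^3\big).
\end{equation}
We call $L=-\Delta+V$ the {\em Jacobi operator} of $\Sigma$. It is nonnegative, and each $C^j$ norm of $V$ is bounded in terms of $g$. We denote the $L^2$ gradient of $\mathcal A$ by $\mathcal H$.

\subsection{Green's functions}\label{green.section}
Let $L=-\Delta+V$ be nonnegative on a closed hyperbolic surface $\H^2/\pi$. Conjugating by the first eigenfunction shows that the spectrum of $L$ on $\H^2$ has a positive lower bound. Hence, for $|\lambda|$ small, $L+\lambda$ has a symmetric Green's function $G_\lambda$ on $\H^2$ that decays exponentially. Ancona \cite{ancona} proved that
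\begin{equation}\label{ancona.ineq}
G_\lambda(x,y)\asymp G_\lambda(x,m)G_\lambda(m,y)
\end{equation}
when $m$ lies within a bounded distance of the segment $[x,y]$. In such estimates we truncate $G_\lambda$ near its pole. He also proved that the Martin boundary is $\partial\H^2$. The Martin kernel is H\"older continuous on the boundary \cite{ancona,AS}.

The {\em Green spectrum} of $L$ is the function
$$\ell_L(\gamma)=-\lim_{n\to\infty}\frac1n\ln G_0(o,\gamma^no),\qquad\gamma\in\pi\setminus\{1\}.$$
Since $G_\lambda$ is log-convex in $\lambda$, the function $\lambda\mapsto\ell_{L+\lambda}(\gamma)$ is continuous at $0$.

\section{Bending almost-Fuchsian surfaces}\label{bending.section}

In this section we use only the metric $\bar h$. Our goal is to bend a flat surface upwards along a given closed geodesic and to close up the result.

\begin{lemm}\label{km.lemma}
For every $\delta>0$ there are $\kappa,R_0>0$ with the following property. Let $R\geq R_0$, let $\gamma$ be a closed geodesic with complex length within $\kappa$ of $2R$, and let $v$ be a unit normal field along $\gamma$ with $\int_\gamma|\nabla v|\leq\kappa$. Then some closed $\delta$-flat surface contains a simple closed curve that is $\delta$-close to $\gamma$ in $C^1$, has conormal $\delta$-close to $v$, and has an embedded collar of width $1/\delta$.
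\end{lemm}

\begin{proof}
Call a pair of pants good if its complex half-lengths are within $\kappa$ of $R$, and call a gluing good if the complex shear between the feet is within $\kappa/R$ of $1$. Take $R$ large depending on $\kappa$. By \cite[Theorem 2.1]{KM}, a closed surface made of good pants and good gluings has a $(1+o(1))$-quasicircle as limit set, where $o(1)\to0$ as $\kappa\to0$. So its minimal representative is $o(1)$-flat.

The feet of the good pants with cuff $\gamma$ are equidistributed at a scale $e^{-qR}$, $q=q(M)>0$, and there is a closed surface as above that uses every good pair of pants (\cite{KW}; see \cite[Theorem 1.3 and Section 3]{alassal}). Choose a component containing a pair of pants with cuff $\gamma$ and foot within $\kappa$ of $v$. We must control the conormal along all of $\gamma$.

Lift $\gamma$ to the axis $(0,\infty)$ of the upper half-space, with the foot at height $1$ and pointing towards $1\in\C$. Follow the seam through the foot to the next cuff, move along that cuff by the shear $s_1$ to a foot of the next pair of pants, follow its seam, and so on. By the cosine rule for right-angled hexagons, the complex lengths $d_j$ of these seams satisfy $\tau_j:=\tanh(d_j/2)=e^{-R/2}(1+O(\kappa))$. Up to the symmetry $z\mapsto1/z$, one endpoint of the $k$th cuff is $z_1$, where
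$$z_k=\tau_k,\qquad z_j=\frac{\tau_j+e^{s_j}z_{j+1}}{1+\tau_je^{s_j}z_{j+1}}.$$
Fix $T$ large and let $k\leq R-T$. Then $\sum|s_j-1|\leq\kappa$. By induction $|z_j|\asymp e^{k-j-R/2}$ and the $j$th denominator is $1+O(e^{-T-j})$. Hence $\arg z_1=O(\kappa+e^{-T})$.

Near each point of the axis the minimal surface is $o(1)$-close to a plane containing the axis, and the boundary of this plane follows the limit set at the corresponding scale. So, up to distance $R/2-T$ from the foot, the conormal is within $O(e^{-T})+o(1)$ of the parallel transport of the foot. The same holds at the second foot. On the two remaining arcs, of length $O(T)$, the conormal turns by $o(1)T$. We choose first $T$ and then $\kappa$. The collar is obtained in a finite cover by Scott's theorem.
\end{proof}

\begin{prop}\label{cap.prop}
For every $\delta>0$ there is $\eta>0$ with the following property. Let $\alpha$ be a closed geodesic of length at least $2$ and $v$ a unit normal field along $\alpha$ with $|\nabla v|\leq\eta$. Then there is a compact oriented $\delta$-flat surface $Z$ whose boundary has an embedded collar of width $1/\delta$ and consists of eight curves. Each is $\delta$-close to $\alpha$ in $C^1$ and has inward conormal $\delta$-close to $v$. Four of them induce each orientation of $\alpha$.
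\end{prop}

We call $Z$ a {\em cap} for $(\alpha,v)$. It may be disconnected.

\begin{proof}
It suffices to obtain $O(\delta)$ in place of $\delta$. Take $\kappa\leq\delta$ as in Lemma \ref{km.lemma}, $\eta\ll\kappa$, and $R$ large. Divide $\alpha$ by points $x_1,\dots,x_m$ into arcs of equal length $s\in[1,2]$.

Let $H$ be the $m$-fold cyclic cover of the hyperbolic pair of pants with cuff lengths $s,s,2R$ that has two {\em outer} boundary curves of length $ms$ and $m$ {\em inner} ones of length $2R$. The outer curves are joined by $m$ orthogonal {\em rungs} of length $T=R+O(1)$. The surface $H$ lies within a bounded distance of the outer curves and the rungs.

Map both outer curves to $\alpha$, and extend over their neighborhoods by the ruled surface $\exp(rv)$. By mixing of the frame flow \cite{moore}, for $R$ large there is a geodesic segment of length $T$ that carries a frame $\eta$-close to $(x_j;v,\alpha')$ to a frame $\eta$-close to $(x_j;-v,\alpha')$. Map a neighborhood of the $j$th rung isometrically to the totally geodesic strip along this segment determined by the frame.

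In the universal cover these maps overlap in regions of bounded size, where they agree up to $O(\eta)$. A partition of unity gives an $O(\eta)$-flat immersion of $H$, extended by unit collars. Each inner curve passes through four overlap regions and is mapped to a geodesic elsewhere. Hence it is $O(\eta)$-close to a closed geodesic $\gamma$ of complex length $2R+O(\eta)$, and its inward conormal is $O(\eta)$-close to a normal field $w$ along $\gamma$ with total turning $O(\eta)$.

Let $w_i$, $0\leq i\leq l=\lceil1/\delta\rceil$, be the rotation of $w$ by the angle $i\pi/l$. Apply Lemma \ref{km.lemma} to each $(\gamma,w_i)$ and cut the resulting surface along the curve. This gives surfaces $F_i$ with two boundary curves, whose inward conormals are close to $-w_i$ and $w_i$.

Join the first boundary curve of $F_0$ to the inner curve of $H$. Join the second boundary curve of $F_i$ to the first one of $F_{i+1}$. Since $w_l=-w$, we can join the second boundary curve of $F_l$ to the same inner curve of another copy of $H$. At each junction both sides are graphs with $C^2$ norm $O(\delta)$ over a ruled annulus, so we can smooth it and keep the surface $O(\delta)$-flat.

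Do this for all inner curves, discard closed components, and let $Z$ be the orientation double cover. An essential arc between boundary points of $Z$ either runs along a rung or crosses a collar of some $F_i$, and so has length at least $1/\delta$. This gives the collar.
\end{proof}

Fix a small $t>0$, then $\delta\ll t$, and then $\eta\ll\delta$. Let $S$ be a closed oriented $\eta$-flat surface with upward unit normal $\nu$. Let $\alpha$ be a closed geodesic of $S$ of length at least $3$, with conormal $w$. It is $O(\eta)$-close to a closed geodesic of $M$. So there are caps $Z^\pm$ for normal fields $O(\eta)$-close to $\pm w\cos t+\nu\sin t$.

Let $S'$ be a finite cover of $S$. Let $B\subset S'$ consist of one or two simple closed geodesics that map to $\alpha$ with degree one and have disjoint embedded unit collars. Take eight copies of $S'$, four with each orientation, and cut them along $B$. For each curve in $B$, attach a copy of $Z^+$ to the eight boundary curves with outward conormal $w$, and a copy of $Z^-$ to the other eight. Smoothing the junctions gives a closed oriented $O(t)$-flat surface $S_B$. Given $\varepsilon>0$, we choose $t$ so small that all its components represent classes in $S_\varepsilon(M)$.

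\begin{lemm}\label{above.lemma}
Let $\tilde U\subset\tilde S$ be a lift of a component of $S'\setminus B$, and $\tilde S_B$ a lift of $S_B$ that contains $\tilde U$ apart from the smoothing. Outside a bounded neighborhood of $\tilde U$, every point $x\in\tilde S_B$ lies above $\tilde S$ and satisfies $\dist(x,\tilde S)\geq\frac12\dist(x,\tilde U)-C$. The constants depend only on $t$.
\end{lemm}

\begin{proof}
Up to a distance $C\ln(1/t)$ from $\partial\tilde U$, the lifted cap is locally close to a half-plane leaving $\tilde S$ upwards at the angle $t$. So along a geodesic of $\tilde S_B$ that leaves $\tilde U$ orthogonally, the signed distance $r$ to $\tilde S$ soon satisfies $r\geq10$ and $r'>1/2$. While $r\geq10$ we have $r''\geq(1-r'^2)/2-O(t)$, so both inequalities persist.
\end{proof}

\section{Areas and Green's functions}

The aim of this section is the following theorem.

\begin{thm}\label{green.thm}
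For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $g_1,g_2$ be negatively curved metrics on $M$ with the same marked area spectrum on $S_\varepsilon(M)$, and let $S$ be a closed oriented $\eta$-flat surface. Then the Jacobi operators of the highest least area surfaces homotopic to $S$ for $g_1$ and for $g_2$ have the same Green spectrum.
\end{thm}

Fix $g$ and $S$, and let $\pi,N,\Sigma,L$ be as in Section \ref{least.section}. Areas are measured with $g$. We identify the covers of $S$ with those of $\Sigma$, and closed geodesics with their homotopy classes. Constants may depend on $g$, $S$, and $\alpha$, but not on the cover or on the position of $B$ in it.

\begin{lemm}\label{excess.lemma}
For every $\delta>0$ there is $\kappa>0$ such that, if $\Sigma'$ is a finite cover of $\Sigma$ and $F$ is a surface in $N$ homotopic to $\Sigma'$, then
$$\area(F)\geq\area(\Sigma')+\kappa\,\area(F\cap\{\mathrm{height}\geq\delta\}).$$
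\end{lemm}

\begin{proof}
Let $\psi:N\to[0,1]$ be smooth, equal to $0$ at heights at most $\delta/2$ and to $1$ at heights at least $\delta$. The metric $g_\kappa=(1-\kappa\psi)g$ is a constant multiple of $g$ on each end of $N$, so it has least area surfaces homotopic to $\Sigma$.

As $\kappa\to0$, these subconverge to least area surfaces for $g$, which have height at most $0$. So for $\kappa$ small they miss the support of $\psi$, and $\Sigma$ is least area for $g_\kappa$. By (L2), so is $\Sigma'$. This is the claimed inequality.
\end{proof}

\begin{lemm}\label{decay.lemma}
For every small $\lambda>0$ there is $\delta>0$ with the following property. Let $\Omega$ be a closed region in a cover of $\Sigma$. Let $u\geq0$ have minimal graph and $C^2$ norm at most $\delta$ on the unit neighborhood $\Omega_1$ of $\Omega$.
\begin{itemize}
\item[(i)] We have $(L+\lambda)u\geq0$ on $\Omega$.
\item[(ii)] Suppose that $u$ tends to $0$ at infinity, and that $w>0$ solves $(L-\lambda)w=0$ on $\Omega_1$. If $u\leq w$ on $\partial\Omega$, then $u\leq w$ on $\Omega$.
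\end{itemize}
\end{lemm}

\begin{proof}
By the Harnack inequality, the first two derivatives of $u$ and $w$ on $\Omega$ are bounded by multiples of $u$ and $w$. In particular $|Lu|\lesssim\delta u$, which gives (i).

Let $\phi>0$ be the first eigenfunction of $L$ on $\Sigma$. By the implicit function theorem there are functions $u_s=s\phi+O(s^2)$ with $u_s-s\phi\perp\phi$ and $\mathcal H(u_s)=\mu(s)\phi$. The derivative of $\mathcal A(u_s)$ is $\mu(s)\int\phi^2$. For small $s>0$ we have $\mathcal A(u_s)>\mathcal A(0)$, because $\Sigma$ is the highest minimizer. So $\mu(s)>0$ for arbitrarily small $s>0$.

For such $s$ we have $L'(u-u_s)\leq0$, where $L'$ is a linear operator with coefficients $O(\delta)$-close to those of $L$. Also $L'w>0$ if $\delta\ll\lambda$. The quotient $(u-u_s)/w$ is negative near infinity and at most $1$ on $\partial\Omega$. By the maximum principle it is at most $1$ on $\Omega$. Letting $s\to0$ gives (ii).
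\end{proof}

Let $F$ be a least area surface homotopic to $S_B$, and set $\Sigma'_r=\{x\in\Sigma':\dist(x,B)\geq r\}$. The next lemma says that the bending has only a local effect.

\begin{lemm}\label{local.lemma}
There are a constant $r_0$, a function $\delta(r)$ tending to $0$ as $r\to\infty$, and a function $c(r)>0$ such that the following holds. Suppose $r\geq r_0$ and the curves of $B$ have disjoint embedded collars of width $r+1$. Then the subsurface of $F$ corresponding to the $i$th copy of $S'\setminus B$ is isotopic in $F$ to the graph of a function $u_i>0$ on $\Sigma'_r$. This function has $C^2$ norm at most $\delta(r')$ on $\Sigma'_{r'}$ for all $r'\geq r$, and $u_i\geq c(r)$ on $\partial\Sigma'_r$.
\end{lemm}

\begin{proof}
{\em Step 1: an area bound.} Each component of $F$ is embedded in the corresponding cover of $M$, which is a product of a component of $S_B$ with $\R$, and it stays within distance $K$ of that component. Over each junction curve consider the normal annulus of width $2K$, which has bounded area. After a small perturbation of the annulus, $F$ meets it transversally, and the intersection contains an essential circle. Cut $F$ along one such circle for each junction, and let $F_i$ be the piece corresponding to the $i$th copy of $S'\setminus B$.

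Adding annuli of bounded area to $F_i$ gives a closed surface homotopic to $\Sigma'$. Hence $\area(F_i)\geq\area(\Sigma')-C$. On the other hand, attaching the caps to eight copies of $\Sigma'\setminus B$ shows that $\area(F)\leq8\,\area(\Sigma')+C$. Therefore $\area(F_i)\leq\area(\Sigma')+C$. By Lemma \ref{excess.lemma} and the curvature bounds, for each $\delta>0$,
\begin{equation}\label{bad.balls}
\parbox{0.8\textwidth}{the points of $F_i$ of height at least $\delta$, away from a bounded neighborhood of $B$, are covered by $C(\delta)$ unit balls.}
\end{equation}
By Lemma \ref{above.lemma} and (L2), the plane $\tilde F$ through a lift of a component of $F_i$ lies strictly above $\tilde\Sigma$.

{\em Step 2: the height tends to $0$ away from $B$.} Otherwise there are covers and points $y_k\in F_i$ of height at least $\delta_1>0$ with $\dist(y_k,B)\to\infty$. By \eqref{bad.balls} their heights are bounded, so we can lift them to a compact subset of $\H^3$. Fix $o\in\tilde\Sigma$. After passing to a subsequence, each of the balls in \eqref{bad.balls} either stays bounded or escapes to infinity.

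It follows that there is $\rho_0$ such that, for each $\rho>\rho_0+1$ and all large $k$, the lifted piece over the annulus $\{\rho_0\leq d(\cdot,o)\leq\rho+1\}$ consists of small graphs. They are single valued because $\tilde F$ is properly embedded. Every limit of such graphs tends to $0$ at infinity. By Lemma \ref{decay.lemma} it is bounded by a fixed multiple of $G_{-\lambda}(\cdot,o)$, which is square integrable.

One of the circles in $\tilde F$ lying over $\{d(\cdot,o)=\rho\}$ bounds a disc $\Delta_k\subset\tilde F$ containing $y_k$. This disc is least area, so we can compare it with the graph that is cut off to zero just inside the circle. Insert $\Delta_k$, with the graph cut off to zero just outside the circle, into a finite cover of $\Sigma$ in which the ball of radius $\rho+1$ embeds. By \eqref{expansion} and Lemma \ref{excess.lemma},
$$\limsup_{k\to\infty}\area(\Delta_k\cap\{\mathrm{height}\geq\delta_1/2\})\lesssim\int_{|d(\cdot,o)-\rho|\leq2}G_{-\lambda}(\cdot,o)^2.$$
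The right side tends to $0$ as $\rho\to\infty$, while a neighborhood of $y_k$ bounds the left side from below. This is a contradiction.

{\em Step 3: conclusion.} For $r$ large, the part of $F_i$ over $\Sigma'_r$ is thus a union of small graphs. There is at least one over each component, because the closed surface in Step 1 has degree one over $\Sigma'$. By (L1) and Lemma \ref{above.lemma}, $\tilde F$ stays away from the points of $\tilde\Sigma$ far beyond $\partial\tilde U$. So the sheets lift to $\tilde F$ over $\tilde U$, where they are disjoint and ordered. Let $u_i$ be the lowest one. Its graph is an embedded subsurface of $F$ that carries the same subgroups as $F_i$, so the two are isotopic.

If $u_i$ could be arbitrarily small at a point of $\partial\Sigma'_r$, then by the strong maximum principle arbitrarily large discs in $\tilde F$ would converge to $\tilde\Sigma$. This is impossible beyond $\partial\tilde U$, as we just saw.
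\end{proof}

\begin{proof}[Proof of Theorem \ref{green.thm}]
Fix $\gamma\in\pi\setminus\{1\}$. Choose $\alpha\in\pi$ of translation length at least $3$ on $S$ that does not commute with $\gamma$, and a point $o\in\tilde\Sigma$ on its axis. Set $\beta=\gamma^n\alpha\gamma^{-n}$ and $\hat\Sigma=\tilde\Sigma/\langle\alpha,\beta\rangle$. For $n$ large, $\alpha$ and $\beta$ are simple closed geodesics in $\hat\Sigma$ with disjoint collars that are as wide as we wish.

By Scott's theorem there are finite covers $\Sigma^j$ in which larger and larger compact subsets of $\hat\Sigma$ embed. Using $\Sigma^j$ as the cover, define
$$\mathcal D_j=\area_g(S_\alpha)+\area_g(S_\beta)-\area_g(S_{\alpha\cup\beta})-8\,\area(\Sigma^j),$$
where $\area_g(S_B)$ is the sum of the least areas of the classes of its components. The surfaces $S_B$ do not depend on $g$. So $\mathcal D_j$ is determined by the marked area spectrum on $S_\varepsilon(M)$. By the continuity of $\ell_{L+\lambda}$, the theorem follows from the next claim.
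\medskip

\noindent{\bf Claim:} {\em For each small $\lambda>0$ and all large $n$, with constants independent of $n$,}
$$G_\lambda(o,\gamma^no)\lesssim\liminf_{j\to\infty}\mathcal D_j\leq\limsup_{j\to\infty}\mathcal D_j\lesssim G_{-2\lambda}(o,\gamma^no).$$

We first estimate the Green's function $\hat G_{-2\lambda}$ of $\hat\Sigma$. Its value at $(o,\gamma^no)$ is the sum of $G_{-2\lambda}(o,\omega o)$ over the words
$$\omega=\alpha^{k_0}\gamma^n\alpha^{k_1}\gamma^{-n}\alpha^{k_2}\cdots\gamma^n\alpha^{k_{2l+1}},\qquad l\geq0,\quad k_1,\dots,k_{2l}\neq0.$$
For $n$ large these words trace uniform quasigeodesics. Summing \eqref{ancona.ineq} over the $k_i$ gives
\begin{equation}\label{pingpong}
\hat G_{-2\lambda}(o,\gamma^no)\leq\sum_{l\geq0}\big(C\,G_{-2\lambda}(o,\gamma^no)\big)^{2l+1}\lesssim G_{-2\lambda}(o,\gamma^no).
\end{equation}
In particular $L\geq2\lambda$ on $\hat\Sigma$.

Choose $r$ in Lemma \ref{local.lemma} with $\delta(r-1)\ll\lambda$. For a fixed one of the eight copies, let $u_\alpha,u_\beta,u_{\alpha\beta}$ be the functions associated with $S_\alpha,S_\beta,S_{\alpha\cup\beta}$. Along a subsequence of $j$ they converge locally smoothly to functions on regions of $\hat\Sigma$, which tend to $0$ at infinity. Set $f_\alpha=\hat G_{-\lambda}(\cdot,o)$ and $f_\beta=\hat G_{-\lambda}(\cdot,\gamma^no)$. These are square integrable. By Lemma \ref{decay.lemma} and the minimal growth of Green's functions, the limits satisfy
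\begin{equation}\label{sandwich}
G_\lambda(\cdot,o)\lesssim u_\alpha\lesssim f_\alpha,\qquad G_\lambda(\cdot,\gamma^no)\lesssim u_\beta\lesssim f_\beta,\qquad u_{\alpha\beta}\lesssim f_\alpha+f_\beta.
\end{equation}
By \eqref{pingpong}, for $n$ large $f_\beta$ is very small on the collar of width $r$ around $\alpha$, and likewise with $\alpha$ and $\beta$ exchanged.

{\em Upper bound.} Let $\chi:\hat\Sigma\to[0,1]$ be compactly supported, equal to $1$ on the collar of $\alpha$ and to $0$ on the collar of $\beta$. Over each copy, the graph of $\chi u_{\alpha\beta}$ can be joined to the caps at $\alpha$ of the least area surface for $S_{\alpha\cup\beta}$, and closed up across $\beta$ by $\Sigma^j$. This gives a competitor for $S_\alpha$. Similarly $(1-\chi)u_{\alpha\beta}$ gives one for $S_\beta$. Thus $\mathcal D_j$ is at most the sum over the copies of
$$\mathcal A(\chi u_{\alpha\beta})+\mathcal A((1-\chi)u_{\alpha\beta})-\mathcal A(u_{\alpha\beta})-\mathcal A(0).$$
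The integrand vanishes outside $\{0<\chi<1\}$ and is quadratic there, by \eqref{expansion}.

Take for $\chi$ a function of $f_\alpha/f_\beta$ that passes from $0$ to $1$ on $[1,2]$, multiplied by a cutoff with very large support. Its gradient is bounded by the Harnack inequality, and the contribution of the far cutoff is arbitrarily small. By \eqref{sandwich} and the resolvent identity,
$$\limsup_{j\to\infty}\mathcal D_j\lesssim\int_{\hat\Sigma}f_\alpha f_\beta\leq\lambda^{-1}\hat G_{-2\lambda}(o,\gamma^no).$$
Now apply \eqref{pingpong}.

{\em Lower bound.} For $n$ and $j$ large, $u_\alpha>u_\beta$ on the boundary of the collar of $\alpha$, and the reverse holds for $\beta$. So the graphs of $\max\{u_\alpha,u_\beta\}$, together with the caps of the two least area surfaces, form a competitor for $S_{\alpha\cup\beta}$. The function $v=\min\{u_\alpha,u_\beta\}$ extends over the two collars by $u_\beta$ and $u_\alpha$, and so is defined on all of $\Sigma^j$.

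It follows that $\mathcal D_j$ is at least the sum over the copies of $\mathcal A(v)-\mathcal A(0)$. Since $\Sigma^j$ is least area, each term is nonnegative and at least $\mathcal A(v)-\mathcal A((1-\chi)v)$, for any compactly supported cutoff $\chi$. Let $j\to\infty$ and then $\chi\to1$. Using \eqref{expansion} and $L\geq2\lambda$ on $\hat\Sigma$, we obtain
$$\liminf_{j\to\infty}\mathcal D_j\gtrsim\int_{\hat\Sigma}v^2.$$
By \eqref{sandwich} and \eqref{ancona.ineq}, $v^2\gtrsim G_\lambda(o,\gamma^no)$ near the point $\gamma^{\lfloor n/2\rfloor}o$. This proves the claim.
\end{proof}

\section{An inverse problem at infinity}\label{inverse.section}

This section concerns only Schr\"odinger operators on surfaces.

\begin{thm}\label{inverse.thm}
For $k\in\N$, let $\Sigma_k$ and $S_k$ be closed oriented hyperbolic surfaces with the same fundamental group $\pi_k$. Let $L_k=-\Delta+V_k$ on $\Sigma_k$ and $L_k^0=-\Delta+V_k^0$ on $S_k$ be nonnegative operators with the same Green spectrum. Assume that, in each $C^j$ norm, $V_k$ is bounded and $V^0_k-2$ tends to $0$.

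Then, for $k$ large, there are maps $\n_k:\Sigma_k\to S_k$ that induce the identity on $\pi_k$, have uniformly bounded derivatives of each order, and are such that the average over $\Sigma_k$ of
\begin{equation}\label{defect}
|V_k-2|+|\n_k^*g_{S_k}-g_{\Sigma_k}|+|\nabla d\n_k|
\end{equation}
tends to $0$.
\end{thm}

In the first two subsections $k$ is large and fixed, and we omit it from the notation. Constants in estimates for $L$ may depend on $k$. We identify $\tilde\Sigma$ with $\tilde S=\H^2$ by an equivariant diffeomorphism. The symbol $\epsilon$ denotes a quantity that tends to $0$ as $k\to\infty$.

\subsection{Martin kernels}
Let $P^0(z,\xi)$ be the Martin kernel of $L^0$. The Martin kernel of $-\Delta+2$ is the square of the Poisson kernel $\wp(z,\xi)$. Ancona's estimates hold for $L^0_k$ with constants independent of $k$. So every limit of normalized kernels $P^0(\cdot,\xi)$ is a positive solution of $\Delta f=2f$ that vanishes at the boundary away from $\xi$, hence a multiple of $\wp^2$. By compactness, for each fixed $j\geq1$,
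\begin{equation}\label{close.model}
|\nabla^j(\ln P^0(\cdot,\xi)-2\ln\wp(\cdot,\xi))|\leq\epsilon\quad\text{on }\H^2.
\end{equation}

The Martin kernels of $L$ and $L^0$ define H\"older cocycles $\pi\times\partial\H^2\to\R$ whose periods are the Green spectra. Cocycles with the same periods are cohomologous \cite{ledrappier}. So we can multiply the Martin kernel of $L$ by a positive continuous function of $\xi$ and obtain a kernel $P$ such that
\begin{equation}\label{invariant}
P(x,\xi)/P^0(z,\xi)\text{ is invariant under the diagonal action of }\pi.
\end{equation}
In particular $P\asymp P^0$. We write $P_\xi=P(\cdot,\xi)$.

For solutions $f,f'$ of $Lf=0$, the $1$-form $\omega(f,f')=f{*d}f'-f'{*d}f$ is closed. Here $*$ is the Hodge star of $\Sigma$. The gradient estimate for positive solutions gives $|\omega(P_\xi,P_\zeta)|\lesssim P_\xi P_\zeta$. If $z$ is at distance $d$ from the geodesic $(\xi,\zeta)$ and $q$ is the nearest point, then by \eqref{close.model}
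\begin{equation}\label{product.decay}
P_\xi(z)P_\zeta(z)\lesssim P^0_\xi(q)P^0_\zeta(q)\,e^{-3d}.
\end{equation}
Hence a primitive of $\omega(P_\xi,P_\zeta)$ extends continuously to the two open arcs of $\partial\H^2\setminus\{\xi,\zeta\}$, and is constant on each. Let $\Theta(\xi,\zeta)$ be the difference of the two constants, and define $\Theta^0$ in the same way for $L^0$. By \eqref{close.model} and dominated convergence,
\begin{equation}\label{flux.model}
|\Theta^0(\xi,\zeta)|=(c_0+O(\epsilon))P^0_\xi(q)P^0_\zeta(q),
\end{equation}
where $c_0>0$ is the constant for $-\Delta+2$. The sign is also the one for $-\Delta+2$.

\begin{lemm}\label{flux.lemma}
After multiplying $P$ by a constant, and possibly replacing $*$ by $-*$, we have $\Theta=\Theta^0$. Each primitive of $\omega(P_\xi,P_\zeta)$ takes values between its two boundary values.
\end{lemm}

\begin{proof}
Suppose that $(\xi,\zeta)$ is the axis of some $\gamma\in\pi$. Then the primitive $W$ is $\gamma$-invariant, because the multipliers of $P_\xi$ and $P_\zeta$ are reciprocal. It solves $d(P_\xi^{-2}{*dW})=0$ on a closed annulus, so it lies between its boundary values. It is not constant, since $P_\xi$ and $P_\zeta$ are not proportional. Thus $\Theta(\xi,\zeta)\neq0$.

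Axes are dense, so the second assertion holds for all pairs. By \eqref{invariant}, $\Theta/\Theta^0$ is a continuous $\pi$-invariant function on the space of geodesics. It is therefore a nonzero constant.
\end{proof}

\subsection{A Beltrami equation}
Choose a base point in $\tilde S$ and a boundary point. Use coordinates $z=x+iy$ in the upper half-plane in which these are $i$ and $\infty$. For $t\in\R$ and a function $\varphi$ on $\R$ set
$$p_t(z)=\frac{2}{\pi}\frac{P(z,t)}{P^0(i,t)(1+t^2)^2},\qquad U_\varphi=\int_\R\varphi(t)p_t\,dt,\qquad u=U_1.$$
For the {\em model operator} $-\Delta+2$ we have $p_t=\frac2\pi y^2|z-t|^{-4}$, $u=1/y$, and $U_t=x/y$. By \eqref{close.model}, in general $p_t$ differs from the model by a factor between $cE^{-1}$ and $CE$, where $E(z)=e^{\epsilon d(z,i)}$. Hence, at the point $z=x+iy$,
\begin{equation}\label{moments}
E^{-1}\lesssim yu\lesssim E,\qquad U_{|t-x|}\lesssim E,\qquad U_{|t-x|^2}\lesssim Ey.
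\end{equation}

Let $W(f,f')(z)$ be the integral of $\omega(f,f')$ along the vertical ray from $\infty$ to $z$. We have $|\omega(U_\varphi,U_\psi)|\lesssim U_{|\varphi|}U_{|\psi|}$. So if $\varphi$ is bounded and $\psi$ grows at most linearly, then $W(U_\varphi,U_\psi)$ converges and is a primitive of $\omega(U_\varphi,U_\psi)$.

For $s<t$, the function $w_{st}=W(p_t,p_s)$ has boundary value $0$ outside $[s,t]$ and a constant boundary value $\theta(s,t)>0$ on $(s,t)$. By Lemma \ref{flux.lemma}, $0\leq w_{st}\leq\theta(s,t)$ and $\theta$ is the same as for $L^0$. By \eqref{flux.model}, $\theta(s,t)$ differs from its model value $\frac6\pi(t-s)^{-4}$ by a factor between $(1-O(\epsilon))E^{-2}$ and $(1+O(\epsilon))E^2$, with $E$ evaluated at the top of the geodesic $(s,t)$.

Define
\begin{equation}\label{Y.def}
Y=W(U_t,u)=\iint_{s<t}(t-s)\,w_{st}\,ds\,dt.
\end{equation}
By \eqref{product.decay} there is $C$ such that $w_{st}(z)\geq\theta(s,t)/2$ whenever $x-s$ and $t-x$ lie in $[Cy,2Cy]$. Together with \eqref{moments} this gives
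\begin{equation}\label{Y.bounds}
E^{-2}\lesssim yY\lesssim E^2.
\end{equation}

For $\varphi\in C_c^\infty(\R)$ real valued, set $Y_\varphi=W(U_\varphi,u)$, $m=U_t/u$, $m_\varphi=U_\varphi/u$, and
$$a_\varphi=\frac{Y_\varphi}{Y},\qquad b_\varphi=m_\varphi Y-mY_\varphi+W(U_\varphi,U_t),\qquad f_\varphi=a_\varphi+ib_\varphi.$$
We have $dY=-u^2{*dm}$, $dY_\varphi=-u^2{*dm_\varphi}$, and $\omega(U_\varphi,U_t)=u^2(m_\varphi{*dm}-m{*dm_\varphi})$. It follows that
\begin{equation}\label{beltrami}
db_\varphi=Y(dm_\varphi-a_\varphi\,dm)=\sigma\,{*da_\varphi},\qquad\sigma:=(Y/u)^2.
\end{equation}
So $f_\varphi$ is locally quasiregular. Unless it is constant, it has isolated preimages, all with local degrees of the same sign. In the model case $Y=1/y=u$, and $f_\varphi$ is holomorphic.

\begin{lemm}\label{boundary.lemma}
The map $f_\varphi$ extends continuously to $\R\cup\{\infty\}$, with $f_\varphi(\infty)=0$ and
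$$f_\varphi(x)=\varphi'(x)+i\iint_{s<x<t}\big[\psi(t)(s-x)-\psi(s)(t-x)\big]\theta(s,t)\,ds\,dt,$$
where $\psi=\varphi-\varphi(x)$.
\end{lemm}

\begin{proof}
Let $x$ range over a bounded set and let $y\to0$. Along the vertical line through $x$ we have $E(x+iy')\lesssim(y'+1/y')^\epsilon$. Put $\rho(t)=\psi(t)-\varphi'(x)(t-x)$. Then $|\rho|\lesssim\min\{|t-x|^2,|t-x|\}$, so $U_{|\rho|}\lesssim E\min\{y',1\}$ on that line.

By antisymmetry, $Y_\varphi-\varphi'(x)Y=W(U_\rho,u)$, and \eqref{moments} shows that this is $O(y^{-C\epsilon})$. By \eqref{Y.bounds}, $a_\varphi-\varphi'(x)=O(y^{1-C\epsilon})$.

By antisymmetry again,
$$b_\varphi=m_\rho Y-(m-x)W(U_\rho,u)+W(U_\psi,U_{t-x}).$$
Since $|m_\rho|\lesssim E^2y^2$ and $|m-x|\lesssim E^2y$, the first two terms are $O(y^{1-C\epsilon})$. The form $\omega(U_\psi,U_{t-x})=\omega(U_\rho,U_{t-x})$ has norm $O(E^2\min\{y',1/y'\})$ on the line. So the third term converges uniformly to the integral over the whole line. By Fubini's theorem this is the double integral in the statement, since $w_{st}(x)$ equals $\theta(s,t)$ if $s<x<t$ and $0$ if $x\notin[s,t]$.

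Now let $|z|\to\infty$. Then $E\lesssim(|z|^2/y)^\epsilon$ and $U_{|\varphi|}\lesssim Ey^2|z|^{-4}$. Integrating along the vertical ray gives
$$Y_\varphi=O(|z|^{-3+C\epsilon}),\qquad W(U_\varphi,U_{t-x})=O(|z|^{-2+C\epsilon}).$$
Write $b_\varphi=m_\varphi Y-(m-x)Y_\varphi+W(U_\varphi,U_{t-x})$. By \eqref{moments} and \eqref{Y.bounds}, both $a_\varphi$ and $b_\varphi$ are $O(|z|^{-2+C\epsilon})$.
\end{proof}

Let $\mathbb A$ be the algebra of holomorphic functions on the upper half-plane that are continuous on its closure $\overline{\H}{}^2$, which includes $\infty$. Let $f^*_\varphi\in\mathbb A$ be the function with real part $\varphi'$ on $\R$ and $f^*_\varphi(\infty)=0$. Lemma \ref{boundary.lemma} also holds for the model operator, and there $f_\varphi=f_\varphi^*$.

The bracket in the lemma is $O(\min\{(t-s)^3,t-s\})$, and our bounds on $\theta$ are uniform in $k$. By dominated convergence,
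\begin{equation}\label{boundary.limit}
f_\varphi\to f^*_\varphi\quad\text{uniformly on }\R\cup\{\infty\}\text{ as }k\to\infty,
\end{equation}
for any choice of the coordinates. (For large $|x|$ the boundary values are $O(|x|^{-1})$ uniformly in $k$.)

\subsection{The barycenter map}
From now on constants are independent of $k$. Let $\lambda_z$ be the visual probability measure of $z\in\tilde S_k$, and define
$$\Psi_k(x,z)=\int\frac{P(x,\xi)}{P^0(z,\xi)}\,d\lambda_z(\xi),\qquad x\in\tilde\Sigma_k,\ z\in\tilde S_k.$$
This function is $\pi_k$-invariant by \eqref{invariant}.

In the variable $z$, $\Psi_k$ is a positive combination of the functions $\wp(z,\xi)/P^0(z,\xi)$. The Hessian of $1/\wp$ is $1/\wp$ times the metric. So, by \eqref{close.model}, the Hessian of $\Psi_k(x,\cdot)$ is at least $\Psi_k/2$. The function $\Psi_k(x,\cdot)$ is also proper, because the combination has full support. Let $\n_k(x)$ be its unique minimum point.

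All derivatives of $\Psi_k$ are bounded by multiples of $\Psi_k$. Hence $\n_k$ is a smooth equivariant map with uniformly bounded derivatives.

Take any points $x_k\in\tilde\Sigma_k$. Identify $\tilde\Sigma_k$ and $\tilde S_k$ isometrically with the hyperboloid $\H^2\subset\R^{2,1}$ so that both $x_k$ and $\n_k(x_k)$ become the origin $o$. After passing to a subsequence, $V_k\to V$ locally smoothly, and the measures
$$\Psi_k(o,o)^{-1}\frac{P(x,\xi)}{P^0(o,\xi)}\,d\lambda_o(\xi)$$
converge to measures $\mu_x$ on the unit circle. These are mutually absolutely continuous by the Harnack inequality.

The function $X(x)=\int(1,\xi)\,d\mu_x(\xi)\in\R^{2,1}$ solves $\Delta X=VX$. By \eqref{close.model}, $\Psi_k(x,z)/\Psi_k(o,o)\to-\langle X(x),z\rangle$ locally smoothly. Thus $X(o)=o$, so $\mu_o$ is not a single atom and $X$ is everywhere timelike. Therefore $\n_k$ converges locally smoothly to the radial projection $\n$ of $X$ to $\H^2$.

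\begin{prop}\label{jacobian.prop}
We have $|\det d\n(o)|\leq1$. If equality holds, then $V\equiv2$ and $\n$ is an isometry.
\end{prop}

\begin{proof}
We may assume that $d\n(o)$ is invertible, that is, $X,\partial_1X,\partial_2X$ are independent at $o$. We apply the previous subsection with base point $\n_k(x_k)$ and with a fixed boundary point $\xi_0$ as $\infty$. The functions $1,t,t^2$, divided by $1+t^2$, span the affine functions on the circle. So $u/\Psi_k(o,o)$ converges to a multiple of $\langle X,e\rangle$, where $e=(1,\xi_0)$.

{\em Step 1: the choice of $\xi_0$.} Fix two disjoint closed arcs $I,J$ of the circle. For $(s,t)\in I\times J$, the two values of $w_{st}(x_k)/\theta(s,t)$ obtained by placing $\xi_0$ in one or the other complementary arc add up to $1$. By \eqref{Y.def}, after passing to a subsequence there is an open arc of points $\xi_0$ for which
\begin{equation}\label{Y.lower}
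\liminf_{k\to\infty}Y(x_k)>0.
\end{equation}
Take $\xi_0$ in this arc and not an atom of $\mu_o$. In the limit, $dm$ and $dm_{t^2}$ are independent at $o$. Since $\xi_0$ is not an atom, there is $\varphi_0\in C^\infty_c(\R)$ such that $dm$ and $dm_{\varphi_0}$ are also independent at $o$ in the limit.

{\em Step 2: the limit functionals.} Suppose $c\notin f^*_\varphi(\overline\H{}^2)$. By \eqref{boundary.limit}, for $k$ large the boundary curve of $f_\varphi$ has winding number zero around all points of a fixed neighborhood of $c$. By \eqref{beltrami}, $f_\varphi$ omits this neighborhood. In the same way the maps $f_\varphi$ are bounded uniformly in $k$.

Taking limits along an ultrafilter, define
$$T_x(f^*_\varphi+c)=\lim_k f_\varphi(x)+c,\qquad x\in\H^2,\ c\in\C.$$
Then $T_x$ is $\R$-linear and
\begin{equation}\label{spectrum}
T_xf\in f(\overline\H{}^2).
\end{equation}
The functions $f^*_\varphi+c$ are dense in $\mathbb A$, because they approximate every combination of $1$ and $(z+i)^{-j}$, $j\geq2$, and these combinations are dense. So $T_x$ extends continuously to $\mathbb A$, and \eqref{spectrum} still holds.

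We claim that $T_x$ is $\C$-linear. Write $T_x=T'+T''$, with $T'$ linear and $T''$ antilinear. Then $T'1=1$ and $T''1=0$. Let $f\in\mathbb A$. By \eqref{spectrum}, $T_x(e^{i\vartheta}e^{\zeta f})\neq0$ for all $\vartheta\in\R$ and $\zeta\in\C$. So $|T'e^{\zeta f}|\neq|T''e^{\zeta f}|$, and by continuity from $\zeta=0$ the first is the larger. Thus $\overline{T''e^{\zeta f}}/T'e^{\zeta f}$ is a bounded entire function of $\zeta$ that vanishes at $0$. It vanishes identically, and differentiating gives $T''f=0$.

{\em Step 3: $\sigma$ tends to $1$.} The positive functions $u$ and $Y$ solve $Lu=0$ and $d(u^{-2}{*dY})=0$. So all derivatives of $\ln\sigma$ of positive order are uniformly bounded. By \eqref{beltrami}, $a_\varphi$ and $b_\varphi$ solve elliptic equations with controlled coefficients, and so $f_\varphi$ converges locally smoothly.

By \eqref{beltrami}, \eqref{Y.lower}, and the choice of $\varphi_0$, $|db_{\varphi_0}(x_k)|$ is bounded away from zero. Hence $\sigma(x_k)$ does not tend to $0$, and $x\mapsto T_xf^*_{\varphi_0}$ is not constant. If $\sigma(x_k)\to\infty$, then $\mathrm{Re}\,T_xf$ is independent of $x$ for all $f\in\mathbb A$. By $\C$-linearity so is $T_xf$, which is a contradiction.

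So $\sigma$ converges to a smooth positive function $\sigma_\infty$, and
$$d\,\mathrm{Im}\,T_xf=\sigma_\infty\,{*d}\,\mathrm{Re}\,T_xf\quad\text{for all }f\in\mathbb A.$$
Applying this to $f$ and to $if$ gives $(\sigma_\infty^2-1)\,d\,\mathrm{Re}\,T_xf=0$. For $f=f^*_{\varphi_0}$ the differential is nonzero on a dense set, by unique continuation. Therefore $\sigma_\infty\equiv1$.

{\em Step 4: conclusion.} We have shown that $Y/u\to1$ locally smoothly. Passing to the limit in $d(u^{-2}{*dY})=0$, we find that $1/\langle X,e\rangle$ is harmonic. Since $\Delta X=VX$, this means that
\begin{equation}\label{null}
|\nabla\langle X,e\rangle|^2=\tfrac V2\langle X,e\rangle^2.
\end{equation}
A positive harmonic function $v$ on $\H^2$ satisfies $|\nabla\ln v|\leq1$, and equality at one point forces equality everywhere. So $V\leq2$, and $V(o)=2$ implies $V\equiv2$.

Identity \eqref{null} holds for infinitely many null directions $e$. So at each point the difference of its two sides is a multiple of $\langle e,e\rangle$, as a quadratic form in $e\in\R^{2,1}$. Where $X,\partial_1X,\partial_2X$ are independent, it follows that they are orthogonal and that $\langle\partial_iX,\partial_iX\rangle=-\frac V2\langle X,X\rangle$ in an orthonormal frame. That is, $\n^*g_{\H^2}=\frac V2g_{\H^2}$ at these points.

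In particular $|\det d\n(o)|=V(o)/2\leq1$. If equality holds, then $V\equiv2$, and the set where $d\n$ is an isometry is nonempty, open, and closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse.thm}]
By Proposition \ref{jacobian.prop}, $\sup|\det d\n_k|\leq1+o(1)$. The map $\n_k$ is a homotopy equivalence between surfaces of the same area, so the average of $|\det d\n_k|$ is at least $1$. Hence $|\det d\n_k|\to1$ in measure.

By the equality case of the proposition, \eqref{defect} tends to $0$ along every sequence of points where $|\det d\n_k|\to1$. As \eqref{defect} is uniformly bounded, its average tends to $0$.
\end{proof}

\section{Minimal discs asymptotic to round circles}

From now on $h$ is as in Theorem \ref{main.thm}, and $B^3$ denotes $\H^3$ with the lifted metric $h$. By Benoist--Hulin \cite[Theorem 1.1 and Section 3.3]{BH}, a quasi-isometric embedding $\H^2\to B^3$ is at a bounded distance from a unique harmonic map. The bound depends only on $h$ and on the quasi-isometry constants.

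For a totally geodesic plane $D\subset\H^3$, let $\Phi_D:D\to B^3$ be the harmonic map at a bounded distance from the inclusion. By uniqueness, $\Phi_D$ is $\Gamma$-equivariant in $D$ and depends continuously on $D$ in the locally smooth topology. The continuity is uniform because $M$ is compact.

\begin{thm}\label{discs.thm}
Each $\Phi_D$ is a conformal minimal immersion. Its conformal factor is uniformly bounded above and below, and its Jacobi operator is $-\Delta_D+2$.
\end{thm}

\begin{proof}
There are closed connected $\bar h$-minimal surfaces $S_k$ that are $o(1)$-flat and whose tangent planes become equidistributed in $Gr_2(M)$ (\cite[Proposition 6.1]{LN}, \cite[Theorem 1.1]{alassal}). Give $S_k$ its conformal hyperbolic metric. This metric and the induced one become smoothly close, and the potential of the Jacobi operator tends to $2$ in each $C^j$ norm.

Let $\Sigma_k$ be the highest least area surface for $h$ homotopic to $S_k$. By Theorem \ref{green.thm}, we can apply Theorem \ref{inverse.thm} to the two Jacobi operators.

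Let $\iota_k:\tilde\Sigma_k\to B^3$ be the conformal minimal immersion, which is harmonic. Let $\Phi_k:\tilde S_k\to B^3$ be the harmonic map at a bounded distance from the inclusion. That distance and the derivatives of $\Phi_k$ are bounded uniformly in $k$. By Theorem \ref{inverse.thm}, the tension field $\tau_k$ of $\Phi_k\circ\n_k$ tends to $0$ on average.

The function $d_k=d_h(\iota_k,\Phi_k\circ\n_k)$ descends to $\Sigma_k$ and is uniformly Lipschitz. The metric $h$ is negatively curved, and $\iota_k$ is conformal with conformal factor bounded below. So the Hessian comparison for the distance function on $B^3\times B^3$ gives
$$\Delta\sqrt{1+d_k^2}\geq c\min\{d_k^2,1\}-|\tau_k|.$$
Integrating over $\Sigma_k$, we see that $d_k\to0$ in measure.

Hence there are radii $R_k\to\infty$ and sets $A_k\subset\Sigma_k$, whose proportion of the area tends to $1$, such that $d_k$ and \eqref{defect} tend to $0$ uniformly on the balls of radius $R_k$ centered in $A_k$. The maps $\n_k$ are onto and uniformly Lipschitz, so the proportion of $\n_k(A_k)$ in $S_k$ also tends to $1$.

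By equidistribution, given $D$ we can choose lifts $x_k$ of points of $A_k$ such that the tangent planes of $\tilde S_k$ at $\n_k(x_k)$ converge to a tangent plane of $D$. Then $\tilde S_k\to D$ and $\Phi_k\to\Phi_D$. Along a subsequence, $\n_k$ converges to an isometry $\n$, the potentials converge to $2$, and $\iota_k\to\Phi_D\circ\n$.
\end{proof}

We now study how these discs move. Consider the three-dimensional manifold of co-oriented totally geodesic planes. A tangent vector at $D$ is represented by a Killing field normal to $D$. We identify it with its normal component $e:D\to\R$, which solves $\Delta e=2e$.

\begin{prop}\label{velocity.prop}
The surfaces $\Phi_D(D)$, viewed locally as normal graphs, are $C^1$ functions of $D$. There is a constant $c>0$ such that, for a suitable choice of normal, their normal velocity in the direction $e$ is $c\,e$.
\end{prop}

\begin{proof}
Let $D_t$ be the image of $D$ under the flow of the Killing field, and set $\|e\|_x=|e(x)|+|\nabla e(x)|$. By uniform continuity, $\Phi_{D_t}$ is the normal graph of a function $u_t$ with small $C^2$ norm over the part of $\Phi_D$ where $|t|\,\|e\|_x$ is small. Given $x$, this part contains a ball around $x$ of radius $R$ with $e^{-R}\asymp|t|\,\|e\|_x$.

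Let $r$ be the distance to $x$, and $w=a\cosh r-C_1a^2\cosh^2r$. Then $(-\Delta+2)w\geq2C_1a^2\cosh^2r$. So for $C_1$ large we have $\mathcal H(w)\geq0\geq\mathcal H(-w)$ as long as $a\cosh r$ is small. Take $a$ to be a small multiple of $e^{-R}$, with $w\geq|u_t|$ on the boundary of the ball. The maximum principle gives
$$|u_t(x)|\lesssim|t|\,\|e\|_x.$$

By elliptic estimates the graphs are locally Lipschitz functions of $D$ in each $C^j$ norm. So they are differentiable at almost every $D$. The derivative is a linear map $e\mapsto J_De$, where $J_De$ solves $\Delta f=2f$ on $D$ and $|J_De|(x)\lesssim\|e\|_x$.

A solution of $\Delta f=2f$ with $|f|\lesssim\cosh r$ is the integral of the Martin kernel against a bounded function. By Fatou's theorem $f/\cosh r$ has radial limits at almost every $\xi\in\partial D$, and these limits determine $f$. For $f=J_De$, the limit at $\xi$ is linear in $e$ and vanishes whenever the limit of $e/\cosh r$ does. So it equals $c(D,\xi)$ times the limit of $e/\cosh r$.

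The function $c(D,\xi)$ is measurable and $\Gamma$-invariant. The stabilizer of a pair $(D,\xi)$ in $\mathrm{PSL}(2,\C)$ is not compact, so by Moore's theorem \cite{moore} this function is almost everywhere a constant $c$. Thus $J_De=c\,e$ for almost every $D$.

A Lipschitz map whose derivative agrees almost everywhere with a continuous function is $C^1$. Finally $c\neq0$, since otherwise the discs would not depend on $D$.
\end{proof}

\section{Proof of Theorem \ref{main.thm}}

Let $\gamma$ be a unit speed geodesic of $\H^3$, and let $D_s$ be the plane orthogonal to $\gamma$ at $\gamma(s)$. The velocity of this family is $e=\cosh r$, where $r$ is the distance to $\gamma$.

The maps $\Phi_{D_s}$ together define a continuous map $\H^3\to B^3$ at a bounded distance from the identity. It is locally injective by Proposition \ref{velocity.prop}, and it is proper, so it is a homeomorphism. We use it to regard $s$ and $r$ as functions on $B^3$. By Proposition \ref{velocity.prop}, $s$ is $C^1$ and
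\begin{equation}\label{eikonal}
|\nabla s|_h=\frac{1}{c\cosh r}.
\end{equation}
Set $p(s)=\Phi_{D_s}(\gamma(s))$.
\medskip

\noindent{\bf Claim:} {\em For all $T>0$ we have $d_h(p(0),p(T))=cT$.}
\medskip

Let $t=T/l$ with $l$ large. We define planes $D^j$ and points $q_j=\Phi_{D^j}(x_j)$, starting from $D^0=D_0$ and $q_0=p(0)$. Given $D^j$ and $x_j$, let $D^{j+1}$ be obtained by translating $D^j$ a distance $t$ along its positive normal geodesic at $x_j$. The normal velocity at $q_j$ is $c$. So there is $q_{j+1}\in\Phi_{D^{j+1}}(D^{j+1})$ with $d_h(q_j,q_{j+1})\leq ct+o(t)$, where the error is uniform.

The planes $D^j$ are nested and consecutive ones are at distance $t$. Hence $\dist(D_0,D^l)\geq T$. Letting $l\to\infty$, we obtain a plane $D'$ on the positive side of $D_0$ and a point $q\in\Phi_{D'}(D')$ such that
$$\dist(D_0,D')\geq T\quad\text{and}\quad d_h(p(0),q)\leq cT.$$

Apply \eqref{eikonal} to the common perpendicular of $D_0$ and $D'$, with its own function $r$, and integrate along the $h$-geodesic from $p(0)$ to $q$. We get
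$$T\leq\dist(D_0,D')\leq\int\frac{d\ell}{c\cosh r}\leq T.$$
So equality holds throughout, and $r=0$ along this geodesic. At the initial point this says that the common perpendicular passes through $\gamma(0)$, so it is $\gamma$. Then $D'=D_T$, $q=p(T)$, and $d_h(p(0),q)=cT$. This proves the claim.

The points $p(s)$ are at a uniformly bounded distance from $\gamma(s)$. As $\gamma$ was arbitrary, $|d_h-c\,d_{\bar h}|$ is bounded on $\H^3\times\H^3$. Hence $h$ and $c^2\bar h$ have the same marked length spectrum. By Hamenst\"adt's theorem \cite{ham}, they are isometric by a diffeomorphism homotopic to the identity. Then $\area_h(\Pi)=c^2\area_{\bar h}(\Pi)$ for every $\Pi$, and so $c=1$.\qed

\end{document}
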